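\documentclass[12pt,oneside]{amsart}
\usepackage{typearea}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\hat h_f}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}

\newcounter{maincounter}
\numberwithin{maincounter}{section}
\numberwithin{equation}{section}
\newtheorem{thm}[maincounter]{Theorem}
\newtheorem{lemma}[maincounter]{Lemma}
\newtheorem{cor}[maincounter]{Corollary}
\newtheorem{prop}[maincounter]{Proposition}
\newtheorem*{rhyp}{Reduction Hypothesis}

\begin{document}
\title[Dynamical Lehmer up to Logarithms]{The Dynamical Lehmer Conjecture up to Logarithms for Almost All Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

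\begin{abstract}
The Dynamical Lehmer Conjecture asserts that the canonical height of a wandering point of degree $D$ is at least a constant multiple of $1/D$. We prove this up to a power of $\log D$ for polynomials over a number field that have a common type of bad reduction at one place. In every degree $d\ge 3$, the polynomials with rational coefficients covered by our theorem have density one. The known bounds of polynomial decay for polynomial maps rest on congruences with the Frobenius map. We use instead that ramification forces Galois conjugates to cluster.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with algebraic closure $\Kbar$ and let $f\in K[T]$ be of degree $d\ge 2$. The iterates of $f$ are $f^{(0)}=T$ and $f^{(n+1)}=f\circ f^{(n)}$. A point $x\in\Kbar$ is \textit{$f$-preperiodic} if its orbit $\{f^{(n)}(x):n\ge 0\}$ is finite, and \textit{$f$-wandering} if it is not.

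For each place $w$ of $K$ let $|\cdot|_w$ be the absolute value in $w$ that extends a standard absolute value of $\IQ$, and put $n_w=[K_w:\IQ_w]/[K:\IQ]$. We fix a $K$-embedding of $\Kbar$ into the completion $\IC_w$ of an algebraic closure of $K_w$. The local canonical height of $z\in\IC_w$ is
\[
 \lambda_w(z)=\lim_{n\to\infty}d^{-n}\log\max\{1,|f^{(n)}(z)|_w\}.
\]
If $S$ is the set of conjugates of $x\in\Kbar$ over $K$, then the \textit{canonical height} of $x$ is
\begin{equation}\label{eq:height}
 \hh(x)=\frac1{\#S}\sum_w n_w\sum_{x'\in S}\lambda_w(x').
\end{equation}
It satisfies $\hh(f(x))=d\hh(x)$, differs from the absolute logarithmic Weil height by a bounded function, and is positive exactly at the $f$-wandering points, see Chapter 3 of \cite{Sil}.

The Dynamical Lehmer Conjecture, Conjecture 3.25 in \cite{Sil}, predicts a constant $\kappa>0$ with $\hh(x)\ge\kappa/[K(x):K]$ for all $f$-wandering $x$. The iterated preimages of a wandering point show that nothing better can hold. We will come within a power of the logarithm of this bound under the following local condition.

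\begin{rhyp}
We say that $f$ satisfies the \emph{Reduction Hypothesis} if there is a finite place $v$ of $K$, of residue characteristic $p>d$, such that the coefficients of $f$ are $v$-integral and the degree $\delta$ of the reduction of $f$ at $v$ satisfies
\begin{equation}\label{eq:delta}
 \sqrt d<\delta<d .
\end{equation}
\end{rhyp}

For example, $5T^3+T^2+1$ satisfies the Reduction Hypothesis with $p=5$ and $\delta=2$. Here is our main result.

\begin{thm}\label{thm:main}
For each $d\ge 3$ there exists $A=A(d)>0$ with the following property. Let $K$ be a number field and suppose that $f\in K[T]$ has degree $d$ and satisfies the Reduction Hypothesis. Then there exists $\kappa=\kappa(K,f)>0$ such that every $f$-wandering $x\in\Kbar$ satisfies
\[
 \hh(x)\ge\frac{\kappa}{D(\log 2D)^A}\qquad\text{where}\quad D=[K(x):K].
\]
\end{thm}

The conclusion is insensitive to a finite extension of $K$, to an affine conjugation of $f$, and to replacing $f$ by an iterate. The hypothesis holds for $a_dT^d+\cdots+a_0\in\IZ[T]$, with $d\ge3$, as soon as some prime $p>d$ divides $a_d$ but not $a_{d-1}$. This is the typical situation.

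\begin{cor}\label{cor:density}
Let $d\ge 3$. The conclusion of Theorem~\ref{thm:main} holds
\begin{enumerate}
\item[(i)] for a set of density one of the polynomials of degree $d$ in $\IZ[T]$, ordered by the largest modulus of a coefficient, and
\item[(ii)] for a set of density one of the polynomials $a_dT^d+\cdots+a_0$ of degree $d$ in $\IQ[T]$, ordered by the height of $[1:a_0:\cdots:a_d]$.
\end{enumerate}
\end{cor}

Let us compare this with earlier work. For $f=T^d$ the conjecture is Lehmer's problem, and the best known bound, due to Dobrowolski~\cite{Dob}, also loses a power of $\log D$. His theorem covers the Chebyshev polynomials too. Laurent~\cite{Lau} proved the analogue for elliptic curves with complex multiplication and hence for their Latt\`es maps. As far as we know, these were the only rational maps for which a bound of the strength of Theorem~\ref{thm:main} was available. For an arbitrary rational map, Baker~\cite[Theorem 1.14]{Bak} showed that a field of degree $D$ contains $O(D\log 2D)$ points of canonical height below a small multiple of $1/D$. Applied to an orbit, this gives a lower bound that decays exponentially in $D\log 2D$.

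Habegger and Schmidt~\cite{HS21} carried Dimitrov's proof~\cite{Dim} of the Schinzel--Zassenhaus Conjecture over to dynamics. They obtained the bound $\kappa/D^2$ for certain post-critically finite $T^p+c$, and later~\cite{HS26} for a class of hyperbolic post-critically finite polynomials of prime power degree. Their Schinzel--Zassenhaus estimate was extended to some post-critically bounded maps in~\cite{LT}. Mello~\cite{Mel} proved the bound $\kappa D^{-1}\exp(-c\sqrt{\log 3D})$ for monic integral $f$ that are congruent to $T^d$ plus a constant modulo $p$, where $d$ is a power of $p$. These four papers all need $f$ to lift a Frobenius map. We are not aware of a previous bound of polynomial decay for a set of polynomials of density one in any degree. If $d$ is not a prime power, we know of none for any polynomial that is not conjugate to a power map or, up to sign, to a Chebyshev polynomial.

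Theorem~\ref{thm:main} does not settle the conjecture for any $f$, since the logarithmic factor remains. Its hypothesis is never met by quadratic polynomials or by monic polynomials with integral coefficients. We have not tried to make $A$ small, and we do not claim that $\kappa$ is effective.

Here is an outline of the proof. Suppose $x$ has large degree $D$ and $D\hh(x)$ is less than a high power of $1/\log D$. Choose $t$ with $d^t$ close to $D$. We work at the place $v$. Just outside the unit disc we have $|f(z)|_v=|z|_v^\delta$. A point that spends $k$ steps in this region and then lands near a root of $f$ has a valuation with denominator about $\delta^k$, so it is highly ramified. By equidistribution we expect a proportion of about $(\delta/d)^k$ of the conjugates $x'$ of $x$ to have $f^{(t)}(x')$ of this kind.

Suppose the orbit of such an $x'$ has kept away from the critical points before time $t$. In Section~\ref{sec:clusters} we show that inertia then produces roughly $\delta^k$ conjugates of $x$ in a tiny disc around $x'$. If this happened for most of these $x'$, the clusters would contribute roughly $D(\delta^2/d)^k$ to the valuation of the discriminant of $x$. The product formula allows only $O(D\log D)$, as we show in Section~\ref{sec:det}. Because $\delta^2>d$, this is a contradiction when $k$ is a large multiple of $\log\log D$.

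So the positions of $f^{(t)}(x')$ and of some earlier iterate $f^{(s)}(x')$ are correlated. An equidistribution estimate in two variables converts this into a non-trivial algebraic relation between $f^{(s)}(x)$ and $f^{(t)}(x)$, of degree at most a power of $\log D$. This is done in Section~\ref{sec:relation}. The relation defines a curve with very many points of very small height. In Section~\ref{sec:curves} we apply the same construction to an auxiliary set of points on this curve and find that iterates of $f$ map it onto a curve of much smaller degree. Repeating this, we reach one of finitely many curves, where the Dynamical Bogomolov Theorem of Ghioca, Nguyen, and Ye~\cite{GNY} applies. An induction on $D$ in Section~\ref{sec:proofs} completes the proof.

Several ingredients have precedents. Determinants built from products of iterates come from Baker and Rumely~\cite{BR} and Baker~\cite{Bak}. Proposition~\ref{prop:equi} is a variant of the quantitative equidistribution theorems of Favre and Rivera-Letelier~\cite{FRL} and Yap~\cite{Yap}. Places of bad reduction were used for height lower bounds by Hindry and Silverman~\cite{HiS90} and David~\cite{Dav} on elliptic curves, by Pottmeyer~\cite{Pot} in connection with ramification, and by Looper~\cite{Loo} for polynomials. Mello~\cite{Mel} uses clusters of ramified conjugates, at a place of good reduction, to control drops of the degree along an orbit. Quantitative and uniform forms of the Dynamical Bogomolov Theorem are studied in \cite{MY} and \cite{JY}; we prove the form that we need.

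\section{Constructing Clusters of Conjugates}\label{sec:clusters}

From now on $f$ satisfies the Reduction Hypothesis, and $v$, $p$, $\delta$ are as in its statement. Constants implied by $O$, $\ll$, and $\gg$ depend only on $K$, $f$, and $v$, and ``large'' means large in terms of these data. A set is \textit{stable} if $\mathrm{Gal}(\Kbar/K)$ maps it to itself. We write $\log^+t=\log\max\{1,t\}$. There are constants $c_w\ge0$, all but finitely many of them zero, with
\begin{equation}\label{eq:cw}
 \bigl|\lambda_w(z)-\log^+|z|_w\bigr|\le c_w\quad\text{for all }z\in\IC_w.
\end{equation}
We abbreviate $|\cdot|=|\cdot|_v$ and $\lambda=\lambda_v$.

A \textit{disc} is a set $B(a,r)=\{z\in\IC_v:|z-a|\le r\}$ with $r\in|\IC_v^\times|$. We use some standard facts, see Chapter 3 of \cite{Ben}. The maximum norm $\|\cdot\|_E$ on a disc $E$ is multiplicative on polynomials, and $|g(z)/h(z)|\le\|g\|_E/\|h\|_E$ on $E$ if $g/h$ has no pole there. The preimage of a disc under a non-constant polynomial $g$ is, in a unique way, a finite disjoint union of discs. Each of these is mapped onto the given disc with a well-defined degree, and the degrees add up to $\deg g$. If $g(a+T)=\sum_i b_iT^i$, then the degree of $g$ on $B(a,r)$ is the largest $i\ge1$ that maximizes $|b_i|r^i$, and the maximum is the radius of the image.

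Fix $B=B(0,R)$ with $R$ so large that $\log R\ge c_v+1$ and that $|z|\le R/3$ for all $z\in f^{-1}(B)$. The discs that make up $(f^{(n)})^{-1}(B)$ are the discs \textit{of level $n$}. For such a disc $E$ we let $\deg E$ be the degree of $f^{(n)}$ on $E$. If $n\ge1$, then $f(E)$ is a disc of level $n-1$, and $E$ is contained in a unique disc $E'$ of level $n-1$.

A \textit{set of level $n$} is a union $X$ of discs of level $n$. Its \textit{mass} is $\mu(X)=d^{-n}\sum_{E\subset X}\deg E$. Counting with multiplicity, we have
\begin{equation}\label{eq:count}
 \#\{z\in X:f^{(m)}(z)=b\}=d^m\mu(X)\quad\text{for all }m\ge n\text{ and }b\in B.
\end{equation}

\begin{lemma}\label{lem:discs}
The following hold.
\begin{enumerate}
\item[(i)] We have $\lambda\ll d^{-n}$ on the discs of level $n$, and $\lambda\ge d^{-n}$ outside their union.
\item[(ii)] Let $E$ be a disc of level $n\ge 1$, and let $r$ and $r'$ be the radii of $E$ and $E'$. Then $\log(r'/r)\ge1/\deg E'$.
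\item[(iii)] Let $X$ and $Y$ be sets of level $\ell$ and $k$, and let $j\ge\ell$. Then $X\cap(f^{(j)})^{-1}(Y)$ is a set of level $j+k$ and mass $\mu(X)\mu(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from (\ref{eq:cw}) applied to $f^{(n)}(z)$. For (ii) let $a\in E$ and $m=\deg E'$, and write $f^{(n-1)}(a+T)=\sum_ib_iT^i$. Then $|b_m|r'^m=R$. As $f^{(n-1)}(E)\subset f^{-1}(B)$, we also have $|b_m|r^m\le R/3$. So $(r'/r)^m\ge3$. In (iii), each disc of level $j+k$ lies in a disc of level $\ell$, so the intersection is a set of level $j+k$. We find its mass by counting the roots of $f^{(j+k)}$ in it, using (\ref{eq:count}) twice.
\end{proof}

The reduction of $f$ has degree $\delta$ with $2\le\delta<d$, and that of $f'$ has degree $\delta-1$ because $p>d$. So each of $f$ and $f'$ has roots both inside and outside $B(0,1)$. Let $\alpha$ be a root of $f$ outside $B(0,1)$ for which $\rho=|\alpha|$ is minimal. Let $\gamma_0,\gamma_1$ be roots of $f'$ with $|\gamma_0|\le 1<|\gamma_1|$. The unit disc is mapped to itself, so $0$ and $\alpha$ lie in discs of every level. On the other hand, $f(B(0,r))\supset B(0,r^\delta)$ if $r>1$. We can therefore fix $n_1\ge 1$ such that
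\begin{equation}\label{eq:n1}
 \text{no disc of level at least $n_1$ contains $B(0,\rho)$ or $B(0,|\gamma_1|)$.}
\end{equation}

We call a disc \textit{critical} if $f$ has degree at least $2$ on it. On any other disc $f$ is injective. Let $X_\ell$ be the union of the critical discs of level $\ell$.

\begin{lemma}\label{lem:critical}
We have $\mu(X_\ell)\ll(1-1/d)^\ell$.
\end{lemma}
\begin{proof}
The integers $1,\ldots,d$ are units at $v$. So if $f$ has degree $m$ on a disc, then the disc contains exactly $m-1$ roots of $f'$, counted with multiplicity. In particular, at most $d-1$ discs of level $\ell$ are critical. A disc on which $f$ has degree $d$ contains $\gamma_0$ and $\gamma_1$, and hence $B(0,|\gamma_1|)$. By (\ref{eq:n1}), the degree of $f$ on a disc of level at least $n_1$ is at most $d-1$. Thus $\deg E\le d^{n_1}(d-1)^\ell$ for all $E$ of level $\ell$.
\end{proof}

Let $K_v^{\mathrm{nr}}$ be the maximal unramified extension of $K_v$ and let $I$ be its absolute Galois group. The group $I$ acts on $\IC_v$ by isometries that commute with $f$. It sends an element of $\Kbar$ to its conjugates over $K$.

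\begin{lemma}\label{lem:ramified}
For each $k\ge1$ there is a set $Y_k$ of level $k+n_1$ with $\mu(Y_k)\gg(\delta/d)^k$ such that the $I$-orbit of any $z\in Y_k\cap\Kbar$ has $\gg\delta^k$ elements.
\end{lemma}
\begin{proof}
Let $E_0$ be the disc of level $n_1$ that contains $\alpha$. By (\ref{eq:n1}) its radius is less than $\rho$, so all of its points have absolute value $\rho$. We set
\[
 Y_k=\bigl\{z\in\IC_v:|z|=\rho^{1/\delta^k}\text{ and }f^{(k)}(z)\in E_0\bigr\}.
\]
A disc of level $k+n_1$ that meets $Y_k$ is mapped onto $E_0$ by $f^{(k)}$. It does not contain $0$, since $|f^{(k)}(0)|\le 1$. So the absolute value is constant on it, and it lies in $Y_k$. Hence $Y_k$ is a set of level $k+n_1$.

For $1<|z|<\rho$, the term of degree $\delta$ in $f(z)$ is strictly larger than all others and $|f(z)|=|z|^\delta$. The Newton polygon then shows that $f-y$ has exactly $\delta$ roots of absolute value $|y|^{1/\delta}$ whenever $1<|y|\le\rho$. So each point of $E_0$ has $\delta^k$ preimages under $f^{(k)}$ in $Y_k$, and $\mu(Y_k)=(\delta/d)^k\mu(E_0)$ by (\ref{eq:count}).

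Write $\rho=p^{a/b}$ with positive integers $a$ and $b$. If $z\in Y_k\cap\Kbar$, then the ramification index of $K_v(z)/\IQ_p$ is at least $\delta^k/a$. The size of the $I$-orbit of $z$ is the ramification index of $K_v(z)/K_v$, which is therefore $\gg\delta^k$.
\end{proof}

\begin{prop}\label{prop:cluster}
Let $t\ge\ell\ge1$ and $k\ge 1$. Suppose $x\in\Kbar$ satisfies $f^{(t)}(x)\in Y_k$ and $f^{(s)}(x)\notin X_\ell$ for all $0\le s<t-\ell$. Then $x$ lies in a disc $E$ of level $t$ such that $\deg E'\le d^\ell$ and such that $E$ contains $\gg\delta^k/(d!)^\ell$ conjugates of $x$ over $K$.
\end{prop}
\begin{proof}
As $Y_k\subset B$, the point $x$ lies in a disc $E$ of level $t$. For $s<t-\ell$ let $G_s$ be the disc of level $\ell$ that contains $f^{(s)}(x)$. By hypothesis $f$ is injective on $G_s$. The disc $f^{(s)}(E')$ has level $t-1-s\ge\ell$, so it lies in $G_s$. Hence $f^{(t-\ell)}$ is injective on $E'$ and $\deg E'\le d^{\ell-1}$.

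The field $K_v^{\mathrm{nr}}$ has exactly one extension of each degree prime to $p$, and these extensions are ordered by divisibility of the degree. Let $I_\ell\subset I$ be the subgroup that fixes the extension of degree $(d!)^\ell$. A root of $f^{(\ell)}$ is reached from $K_v^{\mathrm{nr}}$ by $\ell$ successive extensions of degree at most $d$. Its degree divides $(d!)^\ell$, so $I_\ell$ fixes it. Every disc of level $\ell$ contains such a root and is therefore mapped to itself by $I_\ell$.

Let $\sigma\in I_\ell$ and put $E_s=f^{(s)}(E)$. We show $\sigma(E_s)=E_s$ by descending induction on $s\le t-\ell$. The disc $E_{t-\ell}$ has level $\ell$, which settles the first case. Let $s<t-\ell$. Both $E_s$ and $\sigma(E_s)$ lie in $G_s=\sigma(G_s)$. Their images under $f$ are $E_{s+1}$ and $\sigma(E_{s+1})=E_{s+1}$. So they coincide, because $f$ is injective on $G_s$.

Thus $E=E_0$ contains the $I_\ell$-orbit of $x$. This orbit maps onto the $I_\ell$-orbit of $f^{(t)}(x)$. The latter has $\gg\delta^k/(d!)^\ell$ elements, by Lemma~\ref{lem:ramified} and since $[I:I_\ell]=(d!)^\ell$.
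\end{proof}

\section{Estimating Determinants}\label{sec:det}

For an integer $n\ge0$ with expansion $n=\sum_i \epsilon_id^i$ in base $d$, we set $e_n=\prod_i(f^{(i)})^{\epsilon_i}$. This polynomial has degree $n$. Let $N\ge 2$ and $n<N$. Then $\sum_i\epsilon_i\le3d\log N$, and (\ref{eq:cw}) gives
\begin{equation}\label{eq:basis}
 \log|e_n(z)|_w\le N\lambda_w(z)+3dc_w\log N
\end{equation}
for all places $w$ and all $z\in\IC_w$.

Our first estimate limits the clustering in a stable set of small height.

\begin{lemma}\label{lem:energy}
Let $S\subset\Kbar$ be a stable set of $D\ge2$ elements with $\sum_{x\in S}\hh(x)\le1$, and let $t$ be an integer with $d^t\ge D$. For a disc $E$ of level $t$ put $\nu_E=\#(S\cap E)$. Then
\[
 \sum_{E\text{ of level }t}\frac{\nu_E(\nu_E-1)}{\deg E'}\ll D\log D.
\]
\end{lemma}
\begin{proof}
Let $\Delta=\det(e_n(x))_{x\in S,\,0\le n<D}$. This is a non-zero multiple of a Vandermonde determinant, and $\Delta^2\in K^\times$. By (\ref{eq:basis}) we have
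\begin{equation}\label{eq:trivial}
 \log|\Delta|_w\le D\sum_{x\in S}\lambda_w(x)+c'_wD\log D,
\end{equation}
where $c_w'=3dc_w$ for finite $w$ and $c'_w=3dc_w+1$ for infinite $w$.

At $v$ we can do better. Let $E=B(a,r)$ be of level $t$, let $E'=B(a,r')$, and fix $\pi\in\IC_v$ with $|\pi|=r'$. By Lemma~\ref{lem:discs}(i) and $d^t\ge D$ we have $D\lambda\ll 1$ on $E'$. So $\|e_n\|_{E'}\le D^{O(1)}$ for $n<D$. Taylor expansion at $a$ writes the row of any $x\in S\cap E$ as
\[
 \sum_{j\ge0}\Bigl(\frac{x-a}{\pi}\Bigr)^j\beta_{E,j},
\]
where the vectors $\beta_{E,j}$ do not depend on $x$ and have entries of absolute value at most $D^{O(1)}$. We do this for every $E$ and expand $\Delta$ by multilinearity. In a non-zero term, the $\nu_E$ rows belonging to $E$ use distinct indices $j$. These add up to at least $\nu_E(\nu_E-1)/2$. With Lemma~\ref{lem:discs}(ii) we obtain
\[
 \log|\Delta|_v\le D\sum_{x\in S}\lambda(x)+O(D\log D)-\sum_E\frac{\nu_E(\nu_E-1)}{2\deg E'}.
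\]
The lemma follows from this, (\ref{eq:trivial}), (\ref{eq:height}), and the product formula.
\end{proof}

The second estimate concerns equidistribution in dimension $r\in\{1,2\}$. The degree of a polynomial in several variables is its total degree. For $z\in\Kbar^r$ we write $\hh(z)=\sum_i\hh(z_i)$. Let $\bP$ be a probability measure on $\Kbar^r$ that has finite support and is invariant under $\mathrm{Gal}(\Kbar/K)$. For $Q\ge1$ we call $\bP$ \textit{$Q$-generic} if
\begin{enumerate}
\item[(a)] $\int\hh\,d\bP\le1/Q$, and
\item[(b)] $\bP(F=0)<1/Q$ for all non-zero $F\in K[T_1,\ldots,T_r]$ with $\deg F\le Q$.
\end{enumerate}

\begin{lemma}\label{lem:geometric}
Let $\bP$ be $Q$-generic and let $N$ be an integer with $32<N\le Q^{1/11}$. Then $\bP(F=0)\le N^{-3}$ for all non-zero $F\in\Kbar[T_1,\ldots,T_r]$ with $\deg F\le2N$.
\end{lemma}
\begin{proof}
A point of measure at least $1/Q$ has at most $Q$ conjugates, and the minimal polynomial of its first coordinate would violate (b). So all points have measure less than $1/Q$.

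It suffices to show $\bP(F=0)<N^{-4}/2$ when $F$ is irreducible over $\Kbar$ and has a coefficient equal to $1$. For $r=1$ we have just done so. Let $r=2$ and assume $\bP(F=0)\ge N^{-4}/2$. The zero sets of the conjugates of $F$ all have the same measure, and two distinct ones share at most $4N^2$ points by B\'ezout's Theorem. If there were $4N^4$ of them, their union would have measure at least
\[
 4N^4\cdot\frac{N^{-4}}2-\frac{(4N^4)^2}2\cdot\frac{4N^2}Q\ge2-\frac{32}N>1.
\]
So there are fewer. The product of the conjugates of $F$ then has coefficients in $K$ and degree at most $8N^5\le Q$. This contradicts (b).
\end{proof}

\begin{prop}\label{prop:equi}
Let $\bP$ be $Q$-generic on $\Kbar^r$, and for $1\le i\le r$ let $Z_i$ be a set of level $\ell_i\le\ell$. Then $Z=Z_1\times\cdots\times Z_r$ satisfies
\[
 \bP(Z)\le\mu(Z_1)\cdots\mu(Z_r)+O(d^\ell Q^{-1/33}).
\]
If $r=1$, then $|\bP(Z)-\mu(Z)|\ll d^\ell Q^{-1/33}$.
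\end{prop}
\begin{proof}
Let $N=d^m$ be the largest power of $d$ with $N\le Q^{1/11}$. We may assume $N>32$ and $d^\ell\le N^{1/2}$, as the claims are trivial otherwise. Put $M=N^r$ and $J=\lfloor N^{1/2}\rfloor$.

Choose $M$ independent points $z^1,\ldots,z^M$ with law $\bP$. Let $\Delta$ be the determinant of the matrix whose $j$-th row lists the values at $z^j$ of the $M$ polynomials $e_{i_1}(T_1)\cdots e_{i_r}(T_r)$ with $0\le i_1,\ldots,i_r<N$. Once the first $j-1$ rows are given, there is a non-zero combination of these polynomials that vanishes at $z^j$ whenever the $j$-th row lies in their span. By Lemma~\ref{lem:geometric} the event $\Omega=\{\Delta\ne0\}$ has probability at least $1-MN^{-3}\ge1-1/N$. As in (\ref{eq:trivial}) we have
\begin{equation}\label{eq:trivial2}
 \log|\Delta|_w\le N\sum_{i,j}\lambda_w(z^j_i)+2c'_wM\log N
\end{equation}
at every place $w$.

To improve this at $v$ we change the basis. Let $\cO$ be the valuation ring of $\IC_v$ and let $\Lambda$ be the $\cO$-module generated by $e_0,\ldots,e_{N-1}$. All elements of $\Lambda$ satisfy (\ref{eq:basis}) at $v$. We set
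\[
 g_i=f^{(m)}\cdot(f^{(\ell_i)})^J\quad\text{and}\quad\Lambda_i=\{b\in\Lambda:b/g_i\text{ has no pole in }Z_i\}.
\]
By (\ref{eq:count}), the polynomial $g_i$ has at most $N\mu(Z_i)+Jd^\ell$ roots in $Z_i$. The quotient $\Lambda/\Lambda_i$ is finitely generated and torsion-free, hence free, and its rank is at most this number. So $\Lambda$ has a basis $\mathcal B_i$ with at most $N\mu(Z_i)+Jd^\ell$ members outside $\Lambda_i$.

Let $b\in\Lambda_i$ and let $z$ lie in a disc $E\subset Z_i$ of level $\ell_i$. We have $\|f^{(\ell_i)}\|_E=R$, and $\|f^{(m)}\|_E\ge R$ since $f^{(m)}(E)\supset B$. From $N\lambda=\lambda\circ f^{(m)}$, (\ref{eq:cw}), and (\ref{eq:basis}) we get $\|b\|_E\le N^{O(1)}\|f^{(m)}\|_E$. Therefore,
\[
 |b(z)|\le|g_i(z)|\frac{\|b\|_E}{\|g_i\|_E}\le N^{O(1)}|f^{(m)}(z)|\Bigl(\frac{|f^{(\ell_i)}(z)|}R\Bigr)^J.
\]
We use (\ref{eq:cw}) again, together with $\log R\ge c_v+1$ and $Jd^\ell\le N$, and find
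\begin{equation}\label{eq:gain}
 \log|b(z)|\le2N\lambda(z)+O(\log N)-J.
\end{equation}

The absolute value $|\Delta|_v$ does not change if we form the columns from the products $b_1(T_1)\cdots b_r(T_r)$ with $b_i\in\mathcal B_i$. The number of columns with $b_i\notin\Lambda_i$ for all $i$ is at most
\[
 M_0=M\bigl(\mu(Z_1)\cdots\mu(Z_r)+3d^\ell N^{-1/2}\bigr).
\]
Let $\nu$ be the number of $j$ with $z^j\in Z$, and put $\nu'=\max\{0,\nu-M_0\}$. Each term in the expansion of the determinant contains at least $\nu'$ entries to which (\ref{eq:gain}) applies. Hence
\begin{equation}\label{eq:gain2}
 \log|\Delta|_v\le2N\sum_{i,j}\lambda(z_i^j)+O(M\log N)-J\nu'.
\end{equation}

The event $\Omega$ and the measure $\bP^M$ are Galois invariant. So the product formula gives $\sum_wn_w\int_\Omega\log|\Delta|_w\,d\bP^M=0$. We insert (\ref{eq:trivial2}) and (\ref{eq:gain2}) and use (a) to obtain
\[
 J\int_\Omega\nu'\,d\bP^M\ll NM/Q+M\log N\ll M\log N.
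\]
It follows that
\[
 M\bP(Z)=\int\nu\,d\bP^M\le M_0+O\Bigl(\frac{M\log N}J\Bigr)+\frac MN.
\]
This proves the first claim, as $N\gg Q^{1/11}$.

Let $r=1$. By Lemma~\ref{lem:discs}(i) and (a), the points that lie in no disc of level $\ell_1$ have measure $O(d^\ell/Q)$. The second claim follows on applying the first to $Z$ and to the union of the remaining discs of level $\ell_1$.
\end{proof}

\section{Constructing a Relation between Two Iterates}\label{sec:relation}

The next proposition is the heart of the paper. We state it for stable sets, rather than for Galois orbits, since we need it in this form in Section~\ref{sec:curves}.

\begin{prop}\label{prop:relation}
There exists $A_0\ge1$, depending only on $d$, with the following property. Let $S\subset\Kbar$ be a stable set whose cardinality $D$ is finite and large, and put $L=\log D$. Suppose
\[
 \sum_{x\in S}\hh(x)\le L^{-A_0},
\]
and let $t$ be an integer with $D\le d^t\le DL$. Then there are an integer $s$ with $0\le s<t$ and an irreducible $F\in K[U,V]$ such that
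\begin{enumerate}
\item[(i)] $\deg F\le L^{A_0}$,
\item[(ii)] $F(U,f^{(t-s)}(U))$ is not the zero polynomial, and
\item[(iii)] $F(f^{(s)}(x),f^{(t)}(x))=0$ for at least $DL^{-A_0}$ elements $x\in S$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\ell$ and then $k$ be the least positive integers with
\begin{equation}\label{eq:parameters}
 (1-1/d)^\ell\le L^{-2}\quad\text{and}\quad(\delta^2/d)^k\ge L^2(d\cdot d!)^\ell.
\end{equation}
Here we use (\ref{eq:delta}), which gives $1+1/d\le\delta^2/d<d$. We have $k\ge\ell$ and $d^k\ge L^2$. Both $\ell$ and $k$ are at most $\log L$ times a constant that depends only on $d$. In particular, $t\ge\ell$. We set
\[
 Q_1=d^{99k}\quad\text{and}\quad Q_2=Q_1^{34},
\]
and fix $A_0$ in terms of $d$ such that $Q_2^2\le L^{A_0}$.

For $0\le s\le t$ let $\bP_s$ and $\bP_{s,t}$ be the images of the uniform probability measure on $S$ under $x\mapsto f^{(s)}(x)$ and $x\mapsto(f^{(s)}(x),f^{(t)}(x))$. The integral of $\hh$ against any of these is at most $2d^tL^{-A_0}/D\le 2L^{1-A_0}\le1/Q_2$.

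Suppose some $\bP_s$ is not $Q_2$-generic. Then condition (b) fails for a polynomial of degree at most $Q_2$, and one of its irreducible factors vanishes on a set of measure at least $Q_2^{-2}$. We regard this factor as a polynomial in $U$ if $s<t$, and in $V$ if $s=t$. In either case the proposition follows. Next suppose $\bP_{s,t}$ is not $Q_1$-generic for some $s$ with $d^{t-s}>Q_1$. In the same way we get an irreducible $F$ of degree at most $Q_1$ that satisfies (iii). Its degree is too small for it to be divisible by $V-f^{(t-s)}(U)$, so (ii) holds as well.

We may thus assume that all $\bP_s$ are $Q_2$-generic and that $\bP_{s,t}$ is $Q_1$-generic whenever $d^{t-s}>Q_1$. We will derive a contradiction. Put $X=X_\ell$ and $Y=Y_k$. Lemmas~\ref{lem:critical} and~\ref{lem:ramified} give $\mu(X)\ll L^{-2}$ and $d^{-2k}\ll\mu(Y)L^{-2}$. By Proposition~\ref{prop:equi} we have
\begin{equation}\label{eq:many}
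 \bP_t(Y)=\mu(Y)+O(d^{-2k})=\mu(Y)\bigl(1+O(L^{-2})\bigr).
\end{equation}
We claim that all $s$ with $0\le s<t-\ell$ satisfy
\begin{equation}\label{eq:independent}
 \bP_{s,t}(X\times Y)\le\mu(X)\mu(Y)+O(d^{-2k})\ll\mu(Y)L^{-2}.
\end{equation}
If $d^{t-s}>Q_1$, this is Proposition~\ref{prop:equi} for $r=2$, since $d^kQ_1^{-1/33}=d^{-2k}$. If $d^{t-s}\le Q_1$, we write the left-hand side as the $\bP_s$-measure of $X\cap(f^{(t-s)})^{-1}(Y)$. By Lemma~\ref{lem:discs}(iii) this set has level $t-s+k+n_1$ and mass $\mu(X)\mu(Y)$. Now Proposition~\ref{prop:equi} for $r=1$ applies, and the error is $\ll Q_1d^kQ_2^{-1/33}=d^{-2k}$.

Let $S'$ be the set of $x\in S$ with $f^{(t)}(x)\in Y$ and $f^{(s)}(x)\notin X$ for all $0\le s<t-\ell$. As $t\ll L$, the estimates (\ref{eq:many}) and (\ref{eq:independent}) yield
\[
 \#S'\ge D\mu(Y)/2\gg D(\delta/d)^k.
\]
By Proposition~\ref{prop:cluster}, each $x\in S'$ lies in a disc $E$ of level $t$ with $\deg E'\le d^\ell$ and $\nu_E=\#(S\cap E)\gg\delta^k/(d!)^\ell$. The last quotient is at least $L^2$ by (\ref{eq:parameters}), so the same lower bound holds for $\nu_E-1$. We sum over $x\in S'$ and obtain
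\[
 \sum_{E\text{ of level }t}\frac{\nu_E(\nu_E-1)}{\deg E'}\gg D\Bigl(\frac\delta d\Bigr)^k\frac{\delta^k}{(d\cdot d!)^\ell}\ge DL^2.
\]
For large $D$ this contradicts Lemma~\ref{lem:energy}.
\end{proof}

\section{Lowering the Degree of a Curve}\label{sec:curves}

By a \textit{curve} of degree $q$ we mean the zero set $\cC\subset\Kbar^2$ of an irreducible $F\in K[U,V]$ of degree $q$ that lies in neither $K[U]$ nor $K[V]$. Its components over $\Kbar$ are conjugate, and none of them is a horizontal or vertical line. The image of a curve under $(f^{(s)},f^{(j)})$ is again a curve. We call $\cC$ \textit{preperiodic} if it has only finitely many images under the iterates of $(f,f)$. The goal of this section is the following statement.

\begin{prop}\label{prop:bogomolov}
There exists $\kappa_0>0$ with the following property. If a curve of degree $q$ contains at least $q^{14}/\kappa_0$ points $z$ with $\hh(z)\le\kappa_0q^{-14}$, then it is preperiodic.
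\end{prop}

We rely on two published results. The first is a special case of Theorem 1.1 of Ghioca, Nguyen, and Ye~\cite{GNY}.

\begin{thm}[Ghioca--Nguyen--Ye]\label{thm:GNY}
Let $g\in K[T]$ have degree at least $2$. Suppose $g$ is not conjugate to a power map or, up to sign, to a Chebyshev polynomial. If an irreducible curve over $\Kbar$ in $\mathbb P^1\times\mathbb P^1$ dominates both factors and contains a sequence of distinct points $(x_n,y_n)$ with $\hat h_g(x_n)+\hat h_g(y_n)\to0$, then it is preperiodic under $(g,g)$.
\end{thm}

This theorem applies to $f$. Indeed, for the excluded polynomials the zero set of the local canonical height at $v$ is a disc. The zero set of $\lambda$ contains $0$ and $\alpha$, but not $B(0,\rho)$.

The second result is Siegel's Lemma in the form of Bombieri and Vaaler~\cite{BV}, see also Sections 2.8 and 2.9 of \cite{BG}. The height of a non-zero vector or linear form is the absolute logarithmic Weil height of the associated projective point. Let $W\subset K^M$ be a non-zero subspace such that $W\otimes\Kbar$ is cut out by linear forms of height at most $\eta$. Then $W$ contains a non-zero vector of height at most
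\begin{equation}\label{eq:siegel}
 \frac{M-\dim W}{\dim W}\Bigl(\eta+\frac12\log M\Bigr)+O(1).
\end{equation}

We say that a curve of degree $q$ is \textit{small} if it contains more than $4q^4$ points $z$ with $\hh(z)\le1/(2q^3)$.

\begin{lemma}\label{lem:siegel}
Let $F$ define a small curve of degree $q$ and put $N=2q^3$. There is a non-zero multiple
\[
 H=\sum_{0\le i,k<N}h_{ik}\,e_i(U)e_k(V)\in K[U,V]
\]
of $F^q$ whose coefficient vector $(h_{ik})$ has height $O(\log N)$.
\end{lemma}
\begin{proof}
The set $Z$ of points $z$ on the curve with $\hh(z)\le1/N$ is stable and has more than $2Nq$ elements. Among the polynomials of degree less than $N$ in each variable, consider those $H$ for which $\partial^jH/\partial V^j$ vanishes on $Z$ for all $0\le j<q$. These conditions define a subspace over $K$; let $W$ be its set of $K$-points. If $H\in W$, then $F$ divides each of these derivatives by B\'ezout's Theorem. Since $F\notin K[U]$, this means that $F^q$ divides $H$. Conversely, $W$ contains all multiples of $F^q$ of degree less than $N$ in each variable. So $\dim W\ge(N-q^2)^2\ge N^2/4$, and the codimension of $W$ is at most $2q^2N$.

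The linear form attached to $(x,y)\in Z$ and $j<q$ has the coefficients $e_i(x)\,(d^je_k/dT^j)(y)$. We show that its height is $O(q\log N)$. Let $n$ be minimal with $d^n\ge N$. Each $e_k$ is a monomial of degree at most $dn$ in $f^{(0)},\ldots,f^{(n-1)}$, and the derivative of $f^{(i)}$ is $\prod_{a<i}f'(f^{(a)})$. For a polynomial, let $\|\cdot\|_w$ denote the largest absolute value of a coefficient if $w$ is finite, and the sum of these absolute values if $w$ is infinite. By induction on $j$, the $j$-th derivative of $e_k$ is a polynomial in $f^{(0)},\ldots,f^{(n-1)}$ of degree at most $qdn$. Its norm is at most $\max\{1,\|f'\|_w\}^{qn}$, multiplied by $(qdn)^q$ if $w$ is infinite. Moreover, $\log^+|f^{(i)}(y)|_w\le N\lambda_w(y)+c_w$ for $i<n$. We bound $e_i(x)$ by (\ref{eq:basis}) and sum over all places. As $N\hh(x,y)\le1$, the height of the form is $\ll qn+q\log(qdn)\ll q\log N$.

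Now (\ref{eq:siegel}) provides a vector of height $\ll(q^2/N)\,q\log N+1\ll\log N$.
\end{proof}

The next lemma is one half of the dynamical Mahler formula of Pi\~neiro, Szpiro, and Tucker~\cite{PST}. We include the short argument.

\begin{lemma}\label{lem:mahler}
Let $g=b\prod_{i=1}^r(T-x_i)\in K[T]$ be non-zero. Let $\beta_w$ be real numbers, almost all zero, such that $\log|g(z)|_w\le\beta_w$ for all $z\in\IC_w$ with $\lambda_w(z)=0$. Then $\sum_i\hh(x_i)\le\sum_wn_w\beta_w$.
\end{lemma}
\begin{proof}
Fix $w$ and $r+1$ distinct $f$-preperiodic points. For each $n$, one of these points, say $y$, has distance bounded away from zero from all $f^{(n)}(x_i)$. Then $\log|f^{(n)}(x_i)-y|_w-\log^+|f^{(n)}(x_i)|_w$ is bounded independently of $n$. The function $\lambda_w$ vanishes at the $d^n$ roots of $f^{(n)}-y$. If $a_d$ is the leading coefficient of $f$, then the product of the values of $g$ at these roots is
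\[
 \pm\, b^{d^n}a_d^{-r(d^n-1)/(d-1)}\prod_i\bigl(f^{(n)}(x_i)-y\bigr).
\]
Letting $n\to\infty$ gives $\beta_w\ge\log|b|_w-\frac r{d-1}\log|a_d|_w+\sum_i\lambda_w(x_i)$. We sum over $w$ and apply the product formula.
\end{proof}

We now intersect a small curve with the graph of an iterate. This produces a set to which Proposition~\ref{prop:relation} applies.

\begin{lemma}\label{lem:graph}
Let $F$ define a small curve of large degree $q$. Let $m$ be the integer with $q^9\le d^m<dq^9$, and let $S$ be the set of roots of $F(U,f^{(m)}(U))$. Then
\[
 \sum_{x\in S}\hh(x)\ll\frac{\log q}q\quad\text{and}\quad\frac{d^{m-1}}2\le\#S\le qd^m.
\]
\end{lemma}
\begin{proof}
Let $H$ and $N$ be as in Lemma~\ref{lem:siegel}. The polynomial $g=H(U,f^{(m)}(U))$ is non-zero because $\deg_UH<N\le d^m$. It is divisible by $F(U,f^{(m)}(U))^q$, which is therefore non-zero too. This gives $\#S\le qd^m$. If $\lambda_w(z)=0$, then (\ref{eq:basis}) yields
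\[
 \log|g(z)|_w\le\log\max_{i,k}|h_{ik}|_w+2c'_w\log N,
\]
with $c_w'$ as in (\ref{eq:trivial}). By Lemma~\ref{lem:mahler} we have $q\sum_{x\in S}\hh(x)\ll\log N\ll\log q$.

It remains to bound $\#S$ from below. Let $\mathcal X$ be the smooth projective model of a component of the curve over $\Kbar$. Its Euler characteristic is at least $-q^2$. The functions $U$ and $V$ on $\mathcal X$ are non-constant of degree at most $q$; let $a\ge1$ be the degree of $U$. Put $b=f(\gamma)$, where $\gamma\in\Kbar$ is a root of $f'$, and consider
\[
 \varphi=\frac{f^{(m)}(U)-b}{V-b}.
\]
We have $\deg\varphi\ge ad^m-q>0$. The Riemann--Hurwitz formula gives
\[
 \deg\varphi\le\#\varphi^{-1}\{0,1,\infty\}+q^2.
\]
A point of $\varphi^{-1}\{0,1,\infty\}$ is a pole of $U$ or of $V$, a zero of $V-b$, a zero of $f^{(m)}(U)-b$, or a point where $U$ takes a value in $S$. Since $f-b$ has at most $d-1$ distinct roots, $f^{(m)}-b$ has at most $d^m-d^{m-1}$. Hence
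\[
 ad^m-q\le3q+a(d^m-d^{m-1})+a\#S+q^2,
\]
and $\#S\ge d^{m-1}-5q^2\ge d^{m-1}/2$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\cC$ be a small curve of large degree $q$. There are integers $s,j\ge0$ with $d^s\le q^5$ and $d^j\le dq$ such that the image of $\cC$ under $(f^{(s)},f^{(j)})$ has degree at most $q^{1/2}$.
\end{lemma}
\begin{proof}
Let $F$ define $\cC$, let $m$ and $S$ be as in Lemma~\ref{lem:graph}, and put $D=\#S$ and $L=\log D$. We have $L\ll\log q$. As $q$ is large, $L^{A_0}\le q^{1/2}/(2d)$ and $\sum_{x\in S}\hh(x)\le L^{-A_0}$. Let $t\ge m$ be minimal with $d^t\ge D$, and put $j=t-m$. Then $d^j\le dq$ and $d^t\le2dD\le DL$.

Proposition~\ref{prop:relation} provides $s<t$ and an irreducible $G\in K[U,V]$ of degree at most $q^{1/2}$, together with a subset $S'\subset S$ such that
\[
 \#S'\ge d^mq^{-1/2}\quad\text{and}\quad G(f^{(s)}(x),f^{(t)}(x))=0\text{ for all }x\in S'.
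\]

We first bound $s$. The elements of $f^{(s)}(S')$ are roots of the non-zero polynomial $G(U,f^{(t-s)}(U))$. So $f^{(s)}(S')$ has at most $q^{1/2}d^{t-s}$ elements, and the same is true of its image $f^{(t)}(S')$. On the other hand, $f^{(t)}$ is at most $qd^j$-to-one on $S$. Indeed, $f^{(t)}(x)$ leaves at most $d^j$ possibilities for $y=f^{(m)}(x)$, and $F(x,y)=0$ then leaves at most $q$ for $x$. Thus
\[
 d^mq^{-1/2}\le qd^j\cdot q^{1/2}d^{m+j-s},
\]
which gives $d^s\le q^2d^{2j}\le d^2q^4\le q^5$.

The polynomial $G(f^{(s)}(U),f^{(j)}(V))$ therefore has degree at most $q^6$. It vanishes at the points $(x,f^{(m)}(x))\in\cC$ with $x\in S'$, and there are more than $q^8$ of these. By B\'ezout's Theorem it is divisible by $F$. So the image of $\cC$ under $(f^{(s)},f^{(j)})$ is contained in the zero set of $G$. The two are equal, as $G$ is irreducible over $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bogomolov}]
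Fix $q_0\ge d$ such that Lemma~\ref{lem:descent} holds for all $q>q_0$. We will take $\kappa_0\le1/5$, so that every curve satisfying the hypothesis of the proposition is small.

By Lemma~\ref{lem:siegel} and Northcott's Theorem there are only finitely many small curves of degree at most $q_0$. If such a curve is not preperiodic, then by Theorem~\ref{thm:GNY} there is $\epsilon>0$ for which it has only finitely many points $z$ with $\hh(z)\le\epsilon$. We can therefore fix $\kappa_0$ such that the proposition holds for all $q\le q_0$.

We proceed by induction on $q$. Let $\cC$ satisfy the hypothesis and have degree $q>q_0$. Let $\Psi=(f^{(s)},f^{(j)})$ be as in Lemma~\ref{lem:descent}, and let $q'\le q^{1/2}$ be the degree of $\cC'=\Psi(\cC)$. The map $\Psi$ is at most $q^7$-to-one and multiplies $\hh$ by at most $q^5$. So $\cC'$ contains at least $q^7/\kappa_0\ge q'^{14}/\kappa_0$ points $z$ with $\hh(z)\le\kappa_0q^{-9}\le\kappa_0q'^{-14}$. By induction, $\cC'$ is preperiodic. Since $\Psi$ commutes with $(f,f)$, each forward image of $\cC$ lies in the preimage under $\Psi$ of one of the finitely many forward images of $\cC'$. Hence $\cC$ is preperiodic.
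\end{proof}

\section{Proof of Main Results}\label{sec:proofs}

We need one more standard observation.

\begin{lemma}\label{lem:ratio}
Let $(x,y)$ be a point on a preperiodic curve of degree $q$, where $x$ is $f$-wandering. Then $\hh(y)\le q\hh(x)$.
\end{lemma}
\begin{proof}
Let $\cC_0$ be a component over $\Kbar$ that passes through $(x,y)$, and let $\cC_n$ be its image under $(f^{(n)},f^{(n)})$. The ratio $\theta$ of the degrees of the functions $V$ and $U$ on $\cC_n$ does not depend on $n$, and $\theta\le q$. On a fixed $\cC_n$, the ratio of the Weil heights of the second and the first coordinate tends to $\theta$ as the height of the first tends to infinity, see Proposition B.3.5 in \cite{HiS00}. There are only finitely many $\cC_n$. We apply this to the points $(f^{(n)}(x),f^{(n)}(y))$ and let $n\to\infty$ to get $\hh(y)=\theta\hh(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
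Let $A_0$ be as in Proposition~\ref{prop:relation} and put $A=16A_0$. Let $D_0$ be large enough for the estimates below; it will not depend on $\kappa$. By Northcott's Theorem we can choose $\kappa\in(0,1]$ such that the theorem holds for all points of degree less than $D_0$ over $K$.

Suppose the theorem fails for this $\kappa$, and let $x$ be a counterexample of least degree $D=[K(x):K]$. Then $D\ge D_0$. Put $L=\log D$, so that $D\hh(x)<L^{-A}$. Let $t$ be the integer with $D\le d^t<dD$. We apply Proposition~\ref{prop:relation} to the set of conjugates of $x$. It yields $s<t$ and an irreducible $F\in K[U,V]$ of degree $q\le L^{A_0}$ such that $F(U,f^{(t-s)}(U))\ne0$. As $F$ has coefficients in $K$, we have
\[
 F(f^{(s)}(x),f^{(t)}(x))=0.
\]

Let $y=f^{(t)}(x)$ and $D'=[K(y):K]$. We claim that
\begin{equation}\label{eq:drop}
 D'\le L^{15A_0}.
\end{equation}
Assume the contrary. Then $y$ and $f^{(s)}(x)$ both have degree at least $D'>q$ over $K$. So $F$ involves both variables and defines a curve. This curve contains the conjugates of $(f^{(s)}(x),y)$. Their number is at least $D'>L^{15A_0}\ge q^{14}/\kappa_0$, and their height is at most
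\[
 2d^t\hh(x)\le2dL^{-16A_0}\le\kappa_0q^{-14}.
\]
By Proposition~\ref{prop:bogomolov} the curve is preperiodic. Now $\hh(y)=d^{t-s}\hh(f^{(s)}(x))$, so Lemma~\ref{lem:ratio} gives $d^{t-s}\le q$. But then $f^{(s)}(x)$ is a root of the non-zero polynomial $F(U,f^{(t-s)}(U))$, whose degree is at most $q^2<D'$. This is impossible, and (\ref{eq:drop}) follows.

In particular, $D'<D$. The point $y$ is $f$-wandering, so it satisfies the theorem by the minimality of $D$. We conclude
\[
 D\hh(x)=\frac D{d^t}\hh(y)\ge\frac\kappa{dD'(\log2D')^A}\ge\frac\kappa{dL^{15A_0}\bigl(\log(2L^{15A_0})\bigr)^A}\ge\frac\kappa{(\log2D)^A},
\]
where the last step holds because $D\ge D_0$. So $x$ is not a counterexample after all.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
We have $\sqrt d<d-1$ because $d\ge3$. So $f=a_dT^d+\cdots+a_0\in\IZ[T]$ satisfies the Reduction Hypothesis if some prime $p>d$ divides $a_d$ and does not divide $a_{d-1}$. For a given $p$, this condition has density $(p-1)/p^2$. The conditions at finitely many primes are independent by the Chinese Remainder Theorem. Hence, for every $P$, the polynomials that fail the hypothesis have upper density at most
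\[
 \prod_{d<p\le P}\Bigl(1-\frac{p-1}{p^2}\Bigr).
\]
This product tends to $0$ as $P\to\infty$, and (i) follows from Theorem~\ref{thm:main}.

For (ii) write $f=(b_dT^d+\cdots+b_0)/b$ with $(b,b_0,\ldots,b_d)\in\IZ^{d+2}$ primitive. The hypothesis holds if some $p>d$ divides $b_d$ and does not divide $bb_{d-1}$. Among all integer vectors this condition has density $(p-1)^2/p^3$. As before, the vectors that satisfy it for no $p>d$ have density zero. The primitive vectors with $bb_d\ne0$ have positive density, which proves (ii).
\end{proof}

\begin{thebibliography}{HiS00}

\bibitem[Bak06]{Bak} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem[BR06]{BR} M.~Baker and R.~Rumely, \emph{Equidistribution of small points, rational dynamics, and potential theory}, Ann. Inst. Fourier \textbf{56} (2006), 625--688.

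\bibitem[Ben19]{Ben} R.~L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Graduate Studies in Mathematics 198, Amer. Math. Soc., 2019.

\bibitem[BG06]{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[BV83]{BV} E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem[Dav97]{Dav} S.~David, \emph{Points de petite hauteur sur les courbes elliptiques}, J. Number Theory \textbf{64} (1997), 104--129.

\bibitem[Dim19]{Dim} V.~Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.

\bibitem[Dob79]{Dob} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem[DSZ26]{LT} \emph{Dynamical Schinzel--Zassenhaus for some postcritically bounded iterations of prime-power degree}, arXiv:2612.22361.

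\bibitem[FRL06]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[GNY19]{GNY} D.~Ghioca, K.~D. Nguyen, and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps}, J. Eur. Math. Soc. \textbf{21} (2019), 1571--1594.

\bibitem[HS21]{HS21} P.~Habegger and H.~Schmidt, \emph{Lower bounds for the canonical height of a unicritical polynomial and capacity}, arXiv preprint, 2021.

\bibitem[HS26]{HS26} P.~Habegger and H.~Schmidt, \emph{Dynamical canonical heights and finite trees}, arXiv:2608.00774.

\bibitem[HiS90]{HiS90} M.~Hindry and J.~H. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser, 1990.

\bibitem[HiS00]{HiS00} M.~Hindry and J.~H. Silverman, \emph{Diophantine geometry: an introduction}, Graduate Texts in Mathematics 201, Springer, 2000.

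\bibitem[JY26]{JY} Z.~Ji and J.~W. Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\mathbb P^1)^n$}, arXiv:2610.40152.

\bibitem[Lau83]{Lau} M.~Laurent, \emph{Minoration de la hauteur de N\'eron--Tate}, S\'eminaire de Th\'eorie des Nombres, Paris 1981--82, Progr. Math. 38, Birkh\"auser, 1983.

\bibitem[Loo21]{Loo} N.~R. Looper, \emph{A Bogomolov property for the canonical height of maps with superattracting periodic points}, arXiv:2106.13003.

\bibitem[MY]{MY} N.~M. Mavraki and J.~W. Yap, \emph{A quantitative dynamical Zhang fundamental inequality and Bogomolov-type problems}, preprint.

\bibitem[Mel26]{Mel} J.~Mello, \emph{Dobrowolski-type lower bounds for canonical heights of polynomials of Frobenius type}, arXiv:2611.32713.

\bibitem[PST05]{PST} J.~Pi\~neiro, L.~Szpiro, and T.~J. Tucker, \emph{Mahler measure for dynamical systems on $\mathbb P^1$ and intersection theory on a singular arithmetic surface}, Geometric methods in algebra and number theory, Progr. Math. 235, Birkh\"auser, 2005.

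\bibitem[Pot12]{Pot} L.~Pottmeyer, \emph{Heights of points with bounded ramification}, arXiv:1201.3327.

\bibitem[Sil07]{Sil} J.~H. Silverman, \emph{The arithmetic of dynamical systems}, Graduate Texts in Mathematics 241, Springer, 2007.

\bibitem[Yap24]{Yap} J.~W. Yap, \emph{Quantitative equidistribution of small points for canonical heights}, arXiv:2410.21679.

\end{thebibliography}

\end{document}
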